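# Asymmetric and Chaotic Steady Gravity Waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical problem of steady irrotational gravity waves over a flat bed has periodic solutions without an axis of symmetry, as well as spatially chaotic solutions. For suitable fixed values of gravity, flux and Bernoulli constant, every bi-infinite word in two letters is realized by a wave whose humps have two different heights, in the prescribed order. The waves are obtained by a reduction in a space of entire trajectories, after which horizontal translation acts as a shift on words. The humps are two nondegenerate solitary waves of equal speed. We find them by proving that the speed of solitary waves has a turning point. No surface tension, vorticity or computer assistance is used.

## 1 Introduction

The study of steady water waves goes back to Stokes. In its simplest form, the problem asks for a surface elevation $\eta(X)$ and a stream function $\Psi(X,Y)$ with

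$$
\begin{aligned}
&\Delta\Psi=0\ \text{ for }0<Y<1+\eta(X),\qquad \Psi=0\ \text{ on }Y=0,\\
&\Psi=m,\quad |\nabla\Psi|^2+2\lambda\eta=1\ \text{ on }Y=1+\eta(X).
\end{aligned}\tag{1.1}
$$

Here $\lambda>0$ is gravity and $m$ is the flux. For $m=1$ there is a uniform flow of unit depth and speed, with Froude number $\lambda^{-1/2}$. Solitary waves asymptotic to this flow were constructed in [11] at small amplitude and in [1] at large amplitude.

The known solutions of (1.1) have a vertical axis of symmetry. For supercritical solitary waves, and for periodic waves with one crest per period, this is forced by the equations [7, 13, 6]. Waves with several crests per period arise in subharmonic bifurcations [4, 15], but they are found within the class of even functions. Whether asymmetric waves exist is a long-standing question; see [14] for background.

Zufiria computed asymmetric waves with six crests per period, for a model equation in finite depth and for the full equations in deep water [26, 27]. Baesens and MacKay predicted heteroclinic and chaotic waves, assuming a nondegenerate fold and an associated center manifold [3]. The rigorous constructions of such complicated profiles that we know of rely on additional effects. They include multi-hump waves with surface tension [5], asymmetric waves with vorticity and critical layers [17], and asymmetric solutions of the capillary-gravity Whitham equation [21]. We know of no earlier proof for (1.1).

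Our method comes from Faye and Scheel [9], who construct center manifolds for nonlocal equations directly in weighted spaces of functions on the line. They border the linearization by coordinates on its kernel, solve by contraction, and recover dynamics from the action of translations. We apply this idea to a chain of large solitary waves in place of a trivial state. The kernel coordinates become the positions of the humps, and the induced dynamics becomes a shift. The construction is related to Lin's method [19]. For Hamiltonian ordinary differential equations, the fact that several homoclinic loops of a saddle generate shift dynamics is due to Turaev and Shilnikov [25].

The construction needs two *nondegenerate* solitary waves of the same speed. Computations show that the speed has a maximum along the solitary branch [20]. Plotnikov proved that the Morse index grows without bound towards the highest wave, and deduced nonuniqueness [22]. Kozlov showed that the first degeneracy occurs at a simple eigenvalue [16]. These results allow a secondary bifurcation in place of a turning point, and they do not provide two nondegenerate waves. We close this gap with an oscillation argument in the spirit of Kwong [18] and Frank and Lenzmann [10].

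**Summary of main results.** For $\lambda\in(0,1)$, let $\tau\in(0,\pi/2)$ be the root of $\tau\cot\tau=\lambda$. Let $S$ be the shift on $\{1,2\}^{\mathbb Z}$, given by $(S\sigma)_j=\sigma_{j+1}$.

**Theorem 1.** *There are $\lambda\in(\frac14,1)$ and solitary waves $\eta_1,\eta_2$ of (1.1) with $m=1$ and crest heights $0<\eta_1(0)<\eta_2(0)$, such that the following holds for all small $\epsilon>0$. For every $\sigma\in\{1,2\}^{\mathbb Z}$, problem (1.1) with $m=\sqrt{1-\epsilon}$ has a smooth solution with $\Psi_Y>0$ and surface*

$$
\eta^\sigma(X)=\sum_{j\in\mathbb Z}\eta_{\sigma_j}(X-X_j)+o(1),\qquad X_{j+1}-X_j=\tau^{-1}\log(1/\epsilon)+O(1),
$$

*as $\epsilon\to0$, uniformly in $X$, $j$ and $\sigma$. On the set of all translates of the $\eta^\sigma$, with the topology of locally uniform convergence, translation is conjugate to a suspension flow over $S$.*

**Corollary 1.** *For these parameters and every $n\ge6$, there is a periodic wave with $n$ humps per minimal period and no vertical axis of symmetry. There are also uncountably many nonperiodic waves, among them waves that connect two different periodic waves. The translation flow has positive topological entropy.*

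**Theorem 2.** *There is an analytic arc of solitary waves, parameterized by crest height, along which $\lambda$ has a strict local minimum $\lambda_*\in(\frac14,1)$. For every $\lambda>\lambda_*$ close to $\lambda_*$, the two waves on the arc are nondegenerate modulo translations.*

**Outline.** Section 2 states the reduction theorem under two hypotheses on a pair of solitary waves, and Section 3 proves it. Section 4 verifies the hypotheses and proves the results above. Two auxiliary arguments are placed in the appendices.

## 2 Chains of solitary waves — main result

### 2.1 Functional-analytic setup and main assumptions

**Conformal variables.** Let $\Sigma=\{\zeta=x+iy: 0<y<1\}$. For a function $f$ of at most polynomial growth, let $\tilde f$ be the harmonic function in $\Sigma$, of polynomial growth, that equals $f$ on the top $y=1$ and vanishes on the bottom $y=0$. Put

$$
Kf=\tilde f_y|_{y=1},\qquad Mf=\tilde f_y|_{y=0},\qquad F_f=\tilde f_y+i\tilde f_x .
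$$

The operators $K$ and $M$ have symbols $\xi\coth\xi$ and $\xi/\sinh\xi$. Explicitly,

$$
\begin{aligned}
&Kf=f+\mathrm{p.v.}\!\int J(t)\big(f-f(\cdot-t)\big)dt,\qquad J(t)=\frac{\pi}{4\sinh^2(\pi t/2)},\\
&Mf=\tfrac\pi4\operatorname{sech}^2(\tfrac\pi2\,\cdot)*f,\qquad K^{-1}f=\Gamma*f,\qquad \Gamma(x)=\sum_{n\ge1\text{ odd}}\frac2{n\pi}e^{-n\pi|x|/2}.
\end{aligned}\tag{2.1}
$$

We will often use the following fact. If $F$ is holomorphic of polynomial growth, real on the bottom, and $\operatorname{Im}F=f$ on the top, then $F'=F_f$. In particular, $F$ is constant when $f=0$.

We study Babenko's equation [2] in finite depth,

$$
N(w):=(K-\lambda)w+B(w,w)=0,\qquad B(u,v)=-\tfrac\lambda2\big(uKv+vKu+K(uv)\big).\tag{2.2}
$$

Its linearization is

$$
L_wv=aKv+K(av)+cv,\qquad a=\tfrac12-\lambda w,\quad c=-\lambda(1+Kw).
$$

**Function spaces.** Fix a small $\alpha>0$, to be chosen in Lemma 3.1. For $s\in\mathbb R$ set

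$$
\omega_s(x)=\operatorname{sech}(\alpha(x-s)),\qquad \|v\|_{k,s}=\|\omega_sv\|_{H^k},\qquad \|v\|_k=\sup_s\|v\|_{k,s}.
$$

The last norm is a uniformly local Sobolev norm. By Appendix A,

$$
\|Kv\|_{2,s}\le C\|v\|_{3,s},\qquad \|B(u,v)\|_{2,s}\le C\|u\|_3\|v\|_{3,s}.\tag{2.3}
$$

**A conservation law.** Define

$$
W=1+F_w,\qquad G=1-F_{w-\lambda w^2},\qquad H(w)=GW|_{y=0}=(1+Mw)\big(1-Mw+\lambda M(w^2)\big).
$$

**Lemma 2.1.** *Let $\|w\|_3<\infty$. Then*

$$
H(w)'=-2M\big(N(w)\,w'\big).\tag{2.4}
$$

*If $N(w)=0$, then $H=H(w)$ is constant and $(1-2\lambda w)|W|^2=H$ on the top. If, in addition, $H>0$ and $\inf(1+Kw)>0$, then $w$ yields a solution of (1.1) with $m=\sqrt H$ and $\Psi_Y>0$, whose surface is given by*

$$
\eta\Big(\int_0^x(1+Kw)\Big)=w(x).\tag{2.5}
$$

*Proof.* On the top, $W=1+Kw+iw'$, and direct computation gives $(1-2\lambda w)\overline W-G=2N(w)$. Hence

$$
GW=(1-2\lambda w)|W|^2-2N(w)W\quad\text{on the top.}\tag{2.6}
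$$

The function $GW$ is bounded, holomorphic and real on the bottom. Its imaginary part on the top is $-2N(w)w'$. This proves (2.4), and shows that $GW$ is constant if $N(w)=0$.

If $\inf(1+Kw)>0$, then reflection across the bottom and the maximum principle give $\inf_\Sigma\operatorname{Re}W>0$. A primitive $z$ of $W$ that is real on the bottom is therefore injective. Suitably translated, it maps $\Sigma$ onto the fluid domain under the surface (2.5). The function $\Psi=\sqrt H\operatorname{Im}z^{-1}$ satisfies $\Psi_Y>0$, and on the surface $|\nabla\Psi|^2=H/|W|^2=1-2\lambda\eta$. ∎

Solutions that decay at infinity have $H=1$.

**Assumptions on the solitary waves.** Fix $\lambda\in(0,1)$. Let $Q_1,Q_2$ be smooth even solutions of (2.2) with $1+KQ_i>0$.

**Hypothesis (H1).** *There are $A_i>0$ and $\tau_1\in(\tau,\pi/2)$ such that $Q_i(x)-A_ie^{-\tau x}$ and each of its derivatives are $O(e^{-\tau_1x})$ as $x\to+\infty$.*

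**Hypothesis (H2).** *The kernel of $L_{Q_i}:H^1\to L^2$ is spanned by $Q_i'$.*

Hypothesis (H2) is what we mean by nondegeneracy modulo translations.

### 2.2 Main result — precise statement

Put $\kappa=2(\tau^2/\sin^2\tau-\lambda)>0$.

**Theorem 3 (Chains and the induced shift).** *Assume (H1) and (H2). For all small $\epsilon>0$ and every $\sigma\in\{1,2\}^{\mathbb Z}$ there are a function $w^\sigma$ and points $x_j=x_j(\sigma)$, with $x_0=0$, that have the following properties.*

1. *(solution) $N(w^\sigma)=0$ and $H(w^\sigma)=1-\epsilon$.*
2. *(shape) Uniformly in $\sigma$ and $j$,*
$$
\Big\|w^\sigma-\sum_jQ_{\sigma_j}(\cdot-x_j)\Big\|_3\le C\epsilon,\qquad x_{j+1}-x_j=\frac1\tau\log\frac{\kappa A_{\sigma_j}A_{\sigma_{j+1}}}{\epsilon}+o(1).
$$
3. *(translation) $w^{S\sigma}=w^\sigma(\cdot+x_1)$ and $x_j(S\sigma)=x_{j+1}(\sigma)-x_1(\sigma)$.*
4. *(continuity) The points $x_j$ and the function $w^\sigma\in C^2_{\rm loc}$ depend continuously on $\sigma$ in the product topology.*

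## 3 Proof of the reduction theorem

Set

$$
\ell=\tau^{-1}\log(1/\epsilon),\qquad R=1+\max_{i,k}\big|\tau^{-1}\log(\kappa A_iA_k)\big|.
$$

We consider positions with $x_{j+1}-x_j=\ell+d_j$, where $d\in\ell^\infty$ and $|d|_\infty\le R$. Choose $p_i\in C_c^\infty(-1,1)$ with $\int p_iQ_i'=1$, and write

$$
Q^j=Q_{\sigma_j}(\cdot-x_j),\qquad p^j=p_{\sigma_j}(\cdot-x_j),\qquad \bar w=\sum_jQ^j .
$$

All constants below are independent of $\sigma$, of $d$, and of small $\epsilon$.

### 3.1 Properties of the linearization

We border the linearization at $\bar w$ by setting

$$
\mathbf L(v,\beta)=\Big(L_{\bar w}v+\sum_j\beta_jp^j,\ \big(\langle v,p^j\rangle\big)_{j}\Big).
$$

For sequences, put $|\beta|_s^2=\sum_j\omega_s(x_j)^2\beta_j^2$. The norm $\sup_s|\beta|_s$ is uniformly equivalent to $|\beta|_\infty$.

**Lemma 3.1.** *If $\alpha$ and $\epsilon$ are small, then $\mathbf L(v,\beta)=(g,b)$ is uniquely solvable in the weighted spaces, and*

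$$
\|v\|_{3,s}+|\beta|_s\le C\big(\|g\|_{2,s}+|b|_s\big)\qquad\text{for all }s\in\mathbb R.
$$

*Proof.* We begin without weights. By Appendix A, $L_{Q_i}$ is self-adjoint and Fredholm of index zero. By (H2), the map

$$
(v,\beta)\mapsto(L_{Q_i}v+\beta p_i,\langle v,p_i\rangle)
$$

is injective: pairing the first component with $Q_i'$ gives $\beta=0$, and then $v=0$. So it is an isomorphism $H^1\times\mathbb R\to L^2\times\mathbb R$.

Choose smooth functions $\chi_j$ with $\sum\chi_j^2=1$ and $|\chi_j^{(k)}|\le C\ell^{-k}$ for $k\le2$. We require that $\chi_j=1$ on $[x_j-\ell/4,x_j+\ell/4]$ and that $\chi_j$ is supported in $[x_{j-1}+\ell/4,x_{j+1}-\ell/4]$. Let $a,c$ be the coefficients of $L_{\bar w}$, and $a_j,c_j$ those of $L_{Q^j}$. If $\mathbf L(v,\beta)=(g,b)$, then $\langle\chi_jv,p^j\rangle=b_j$ and

$$
\begin{aligned}
L_{Q^j}(\chi_jv)+\beta_jp^j={}&\chi_jg+a_j[K,\chi_j]v+[K,\chi_j](av)\\
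&+(a_j-a)\chi_jKv+K\big((a_j-a)\chi_jv\big)+(c_j-c)\chi_jv .
\end{aligned}
$$

Apply (A.1) to the $\ell^2$-valued function $(\chi_j)$. It bounds the sum over $j$ of the squared $L^2$ norms of the commutator terms by $C\ell^{-2}\|v\|_{L^2}^2$. On the support of $\chi_j$, the functions $a_j-a$, $(a_j-a)'$ and $c_j-c$ are $O(e^{-\tau\ell/4})$.

We apply the single-hump isomorphism, sum the squares over $j$, and absorb the errors. This gives

$$
\|v\|_{H^1}+|\beta|_{\ell^2}\le C\big(\|g\|_{L^2}+|b|_{\ell^2}\big).
$$

Since $\mathbf L$ is self-adjoint on $L^2\times\ell^2$ with domain $H^1\times\ell^2$, it is invertible.

Next, conjugate $\mathbf L$ by multiplication with $\omega_s(x)$ and $\omega_s(x_j)$. By (A.2), and because $\omega_s(x)/\omega_s(x_j)=1+O(\alpha)$ on the support of $p^j$, this changes $\mathbf L$ by $O(\alpha)$ in operator norm. For small $\alpha$ we thus obtain invertibility in the weighted spaces, uniformly in $s$. The coefficients have bounded derivatives, so taking difference quotients twice gives the stated estimate. ∎

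### 3.2 Reduction to the positions of the humps

We first solve the bordered equation

$$
N(\bar w+v)+\sum_j\beta_jp^j=0,\qquad \langle v,p^j\rangle=0\ \text{ for all }j .\tag{3.1}
$$

**Lemma 3.2.** *There is $r_0>0$ such that, for small $\epsilon$, equation (3.1) has exactly one solution with $\|v\|_3+|\beta|_\infty\le r_0$. It satisfies $\|v\|_3+|\beta|_\infty\le C\epsilon$.*

*Let $d,d^\circ$ be two gap sequences for the same $\sigma$, both positioned so that $x_0+x_1=0$. Then the corresponding solutions satisfy*

$$
\|v-v^\circ\|_{3,0}\le C\epsilon\,|d-d^\circ|_\infty .\tag{3.2}
$$

*Proof.* Equation (3.1) reads $\mathbf L(v,\beta)=(-E-B(v,v),0)$, where

$$
E=N(\bar w)=\sum_{i\ne j}B(Q^i,Q^j).
$$

The functions $Q_i$, $KQ_i$ and their derivatives are $O(e^{-\tau|x|})$. Also

$$
\sum_{i\ne j}e^{-\tau|x-x_i|-\tau|x-x_j|}\le Ce^{-\tau\ell}=C\epsilon .
$$

Hence $E$ and its derivatives are $O(\epsilon)$. The first assertion follows from Lemma 3.1, (2.3) and the contraction principle.

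Let $\delta=|d-d^\circ|_\infty$ and interpolate linearly between the two configurations. The $j$th hump then moves with speed at most $(1+|j|)\delta$. Differentiating along this path shows that the following bounds hold, also for $x$-derivatives:

$$
|\bar w-\bar w^\circ|\le C\delta(1+|x|),\qquad |E-E^\circ|+\Big|\sum_j\beta_j^\circ(p^j-p^{j\circ})\Big|\le C\epsilon\delta(1+|x|).
$$

Likewise $|\langle v^\circ,p^j-p^{j\circ}\rangle|\le C\epsilon\delta(1+|j|)$. The weight $\omega_0$ absorbs this linear growth. Therefore, in the identity

$$
\mathbf L(v-v^\circ,\beta-\beta^\circ)=\big(E^\circ-E-B(v+v^\circ,v-v^\circ),0\big)-(\mathbf L-\mathbf L^\circ)(v^\circ,\beta^\circ),
$$

the right side has weighted norm at most $C\epsilon(\delta+\|v-v^\circ\|_{3,0})$. Lemma 3.1 gives (3.2). ∎

### 3.3 The reduced equation

Let $w=\bar w+v$ be the function from Lemma 3.2. We evaluate the conserved quantity between the humps: put $s_j=(x_j+x_{j+1})/2$ and $H_j=H(w)(s_j)$.

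**Lemma 3.3.** *If $H_j$ is independent of $j$, then $\beta=0$.*

*Proof.* By (2.4) and (3.1),

$$
H_j-H_{j-1}=2\sum_k\beta_k\int\big(M\mathbf 1_{[s_{j-1},s_j]}\big)\,p^kw' .
$$

We have $\int p^kw'=1+O(\epsilon)$. The kernel of $M$ has mass one and decays exponentially. So the matrix of integrals tends to the identity in operator norm on $\ell^\infty$ as $\epsilon\to0$. ∎

**Lemma 3.4.** *We have*

$$
\frac{1-H_j}{\epsilon}=\kappa A_{\sigma_j}A_{\sigma_{j+1}}e^{-\tau d_j}+\mathcal R_j(d),
$$

*where the supremum and the Lipschitz constant of $\mathcal R_j$ on $\{|d|_\infty\le R\}$ tend to zero with $\epsilon$, uniformly in $j$ and $\sigma$.*

*Proof.* We may take $j=0$ and $s_0=0$. Let $\mathcal H=L^2(\operatorname{sech}^2(\pi x/2)\,dx)$. It contains $e^{\tau_1|x|}$, since $\tau_1<\pi/2$. Write

$$
w=\epsilon^{1/2}\Big(e^{-\tau d_0/2}\big(A_{\sigma_0}e^{-\tau x}+A_{\sigma_1}e^{\tau x}\big)+r\Big).
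$$

We claim that $r\in\mathcal H$ and its Lipschitz constant with respect to $d$ are $o(1)$. There are three contributions.

- By (H1), $Q_i(t)-A_ie^{-\tau t}$ and its derivative are $O(e^{-\tau_1t})$ on all of $\mathbb R$. So the humps $Q^0$ and $Q^1$ contribute $O(e^{-(\tau_1-\tau)\ell/2}e^{\tau_1|x|})$.
- The other humps contribute $O(\epsilon e^{\tau|x|})$. This remains true after inserting the factors $1+|j|$ that arise from differentiating in $d$.
- By Lemma 3.2, $v$ contributes $O(\epsilon^{1/2})$ in $\mathcal H$, with Lipschitz constant of the same order.

Now

$$
1-H(w)(0)=q(w)-\lambda\,Mw(0)\,M(w^2)(0),\qquad q(w)=(Mw(0))^2-\lambda M(w^2)(0).
$$

Both terms are bounded homogeneous polynomials on $\mathcal H$, of degrees two and three. Since $Me^{\nu x}=(\nu/\sin\nu)e^{\nu x}$ for $|\nu|<\pi$, and $\lambda\cdot2\tau/\sin2\tau=\tau^2/\sin^2\tau$, we find

$$
q(b_1e^{-\tau x}+b_2e^{\tau x})=\kappa\, b_1b_2 .
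$$

The lemma follows. ∎

### 3.4 Proof of Theorem 3

By Lemma 3.4, the equations $H_j=1-\epsilon$, $j\in\mathbb Z$, are equivalent to

$$
d_j=\frac1\tau\log\frac{\kappa A_{\sigma_j}A_{\sigma_{j+1}}}{1-\mathcal R_j(d)},\qquad j\in\mathbb Z .
$$

For small $\epsilon$, the right side is a contraction of $\{|d|_\infty\le R\}$ into itself. At its unique fixed point, Lemma 3.3 gives $\beta=0$. Normalizing $x_0=0$, we obtain properties 1 and 2. The construction commutes with translations and with relabeling, so uniqueness gives property 3.

Finally, let $\sigma^n\to\sigma$. Along a subsequence, the gaps converge termwise and the corrections $v$ converge in $C^2_{\rm loc}$. The limit satisfies the same bounds, solves (3.1) with $\beta=0$, and has $H=1-\epsilon$. By uniqueness in the two fixed point problems, it is the solution associated with $\sigma$. This proves property 4. ∎

## 4 Application to steep solitary waves

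We now produce a pair of waves satisfying (H1) and (H2). In this section, a *solitary wave* is a pair $(w,\lambda)$ with $\lambda\in(0,1)$, $w\in H^3$ even, $N(w)=0$, $w(0)>0$ and $1+Kw>0$. We write $\mathcal S$ for the set of those with $w'\le0$ on $(0,\infty)$.

Write $W=e^{\rho-i\theta}$ with $|\theta|<\pi/2$. On the top, $\rho$ is even and $\theta$ is odd. Lemma 2.1 and the holomorphy of $\log W$ give

$$
e^{-2\rho}=1-2\lambda w,\qquad w'=-e^\rho\sin\theta,\qquad K\theta=-\rho'=\lambda e^{3\rho}\sin\theta .\tag{4.1}
$$

On $\mathcal S$ we have $0\le\rho\le\rho(0)$, and $\theta\ge0$ for $x>0$. Following Plotnikov [22], put

$$
V=\lambda e^{3\rho}\cos\theta-\theta',\qquad \mathcal L=K-V .
$$

### 4.1 A priori bounds

We use the following *decay principle*. Let $f$ and $q\ge0$ be bounded, with $|f|\le K^{-1}(q|f|)$ and $q\le q_0<1$ for $|x|\ge R_0$. Then $|f|\le C\|f\|_\infty e^{-\gamma|x|}$, where $C$ and $\gamma>0$ depend only on $q_0$, $R_0$ and $\sup q$. To see this, choose $\gamma<\pi/2$ with $q_0\tan\gamma<\gamma$, note that $K^{-1}e^{-\gamma|x|}\le\gamma^{-1}\tan\gamma\,e^{-\gamma|x|}$, and iterate

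$$
|f|\le q_0K^{-1}|f|+C\|f\|_\infty e^{-\gamma|x|}.
$$

**Lemma 4.1.** *Let $(w,\lambda)\in\mathcal S$.*

1. *The function $w$ is smooth, $w'<0$ on $(0,\infty)$, and the asymptotics in (H1) hold.*
2. *We have $\lambda>1/4$.*
3. *For $\lambda_0<1$ and $C_0>0$, the subset of $\mathcal S$ where $\lambda\le\lambda_0$ and $\rho(0)\le C_0$ is compact in $H^3\times\mathbb R$. On it, $w$ and its derivatives decay exponentially, with uniform bounds.*

*Proof.* (1) The operator $K^{-1}$ maps $L^\infty$ to $C^{1/2}$, and $C^{k,1/2}$ to $C^{k+1,1/2}$. So (4.1) bounds all derivatives of $\rho,\theta,w$ in terms of $\rho(0)$. The decay principle with $q=\lambda e^{3\rho}$ shows that $\theta$, and hence $w$, decays exponentially. By interpolation, so do all derivatives.

For $x,t>0$ we have $\Gamma(x-t)>\Gamma(x+t)$. If $x>t$, the difference is at least $\frac4\pi e^{-\pi x/2}\sinh(\pi t/2)$. Thus (4.1) gives $\theta>0$ on $(0,\infty)$, and $\theta\ge ce^{-\pi x/2}$ for large $x$.

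Let $\gamma_*\in(0,\pi/2]$ be the supremum of the exponential rates at which $w$ and all its derivatives decay. Then $f=-B(w,w)$ and its derivatives decay at every rate below $2\gamma_*$, and $\hat w=\hat f/(\xi\coth\xi-\lambda)$. The expansion

$$
\xi\coth\xi=1+\sum_{n\ge1}\frac{2\xi^2}{\xi^2+n^2\pi^2}
$$

shows that zeros of the denominator have $\xi^2$ real. So its only zeros in $|\operatorname{Im}\xi|<\pi$ are the simple zeros $\pm i\tau$.

Shift the Fourier integral to $\operatorname{Im}\xi=\gamma$, for any $\gamma\in(\gamma_*,2\gamma_*)$ with $\gamma\neq\tau$. This gives $w=Ae^{-\tau x}+O(e^{-\gamma x})$ as $x\to+\infty$, with all derivatives, where the first term is absent if $\gamma<\tau$. The definition of $\gamma_*$ forces $\gamma_*=\tau$ and $A\ne0$. Since $w>0$, we have $A>0$.

(2) Adding $\int N(w)=0$ and $\int wN(w)=0$ gives Starr's identity [24],

$$
(1-\lambda)\int w(1+Kw)=\tfrac32\lambda\int w^2(1+Kw).
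$$

Since $0<\lambda w<1/2$, it follows that $1-\lambda<3/4$.

(3) All derivatives are uniformly bounded, by the proof of (1). Suppose that the waves do not tend to zero uniformly as $x\to\infty$. Then there are waves $w_n$ and points $t_n\to\infty$ with $w_n(t_n)=\delta>0$. A subsequence of $w_n(\cdot+t_n)$ converges locally to a monotone solution of $N=0$ with $H=1$. Its limit at $-\infty$ is a constant solution $b\ge\delta$ with $H=1$. But $N(b)=0$ means $\lambda=2/(2+3b)$, and then

$$
H=(1-2\lambda b)(1+b)^2=1-\frac{b^3}{2+3b}\ne1 .
$$

So the waves tend to zero uniformly. The decay principle then applies uniformly, and the set is precompact.

It remains to check that limits lie in $\mathcal S$. By (4.1), $\|\theta\|_\infty\le\lambda e^{3\rho(0)}\|\theta\|_\infty$. Hence $e^{3\rho(0)}\ge1/\lambda_0$, and limits have $w(0)>0$.

For the condition $1+Kw>0$, consider the pressure

$$
P=\tfrac12(1-|W|^{-2})-\lambda(y+\tilde w-1).
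$$

It is superharmonic, vanishes on the top, and tends to $\lambda(1-y)\ge0$ at infinity. On the bottom, $P_y=-\lambda\operatorname{Re}W<0$. Hence $P\ge0$, and on the top $0\ge P_y=-e^{-2\rho}V$. Therefore, for $x>0$,

$$
(e^{-\rho}\cos\theta)'=e^{-\rho}V\sin\theta\ge0 .
$$

It follows that $1+Kw=e^\rho\cos\theta\ge e^{-C_0}$. ∎

### 4.2 The linearization and its Morse index

Let $Z$ be holomorphic in $\Sigma$, of polynomial growth, $C^1$ up to the boundary, and real on the bottom. Write $Z/W=r+iu$ on the top. Then $r'=Ku$, and (4.1) gives

$$
\operatorname{Re}(Z'/W)=Ku+\rho'r+\theta'u,\qquad \lambda e^{2\rho}\operatorname{Im}Z=\lambda e^{3\rho}u\cos\theta+\rho'r .
$$

Subtracting, we obtain

$$
\mathcal L\operatorname{Im}(Z/W)=\operatorname{Re}(Z'/W)-\lambda e^{2\rho}\operatorname{Im}Z .\tag{4.2}
$$

We use three choices of $Z$.

*Translation.* The choice $Z=1$ gives $\mathcal Lu_{\rm o}=0$ for the odd function $u_{\rm o}=e^{-\rho}\sin\theta$.

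*Dilation.* Let $z$ be the primitive of $W$ with $z(0)=0$. The choice $Z=z$ gives

$$
\mathcal L\operatorname{Im}(z/W)=e^{2\rho}(1-\lambda-3\lambda w).\tag{4.3}
$$

On $\mathcal S$, the function $\operatorname{Im}(z/W)$ is bounded.

*Tangent vectors.* Let $(w,\lambda)\in\mathcal S$, and let $(\phi,\dot\lambda)\in H^3\times\mathbb R$ lie in the kernel of $D_{(w,\lambda)}N$. By (2.6), the variation of $GW$ in this direction is real on both boundaries. It also decays, so it vanishes. Thus the variation of $(1-2\lambda w)|W|^2$ vanishes, that is,

$$
\operatorname{Re}(F_\phi/W)=e^{2\rho}(\lambda\phi+\dot\lambda w).
$$

Take $Z=\int_0^\zeta F_\phi$ and put $T\phi=\operatorname{Im}(Z/W)$. This function lies in $H^1$, since $\theta$ decays exponentially. By (4.2),

$$
\mathcal L\,T\phi=\dot\lambda\,e^{2\rho}w .\tag{4.4}
$$

If $T\phi=bu_{\rm o}$ with $b\in\mathbb R$, then $(Z-b)/W$ is real on both boundaries and hence constant. In that case $\phi\in\mathbb Rw'$. In particular, $T$ is injective on even functions. For even $\phi$,

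$$
T\phi=e^{-\rho}\Big(\phi\cos\theta+\sin\theta\int_0^xK\phi\Big),\tag{4.5}
$$

which is again even.

The essential spectrum of $\mathcal L$ is $[1-\lambda,\infty)$. Let $\mu_1\le\mu_2\le\cdots$ be its min-max values on even functions, and $\nu_1\le\nu_2\le\cdots$ those on odd functions. They depend continuously on $(w,\lambda)\in H^3\times(0,1)$.

For $\Phi\in H^1(\Sigma)$ vanishing on the bottom, define

$$
\mathcal E(\Phi)=\iint_\Sigma|\nabla\Phi|^2-\int V\,\Phi(x,1)^2dx .
$$

Among functions with trace $u$ on the top, the unique minimizer of $\mathcal E$ is $\tilde u$, and $\mathcal E(\tilde u)=\langle\mathcal Lu,u\rangle$.

**Lemma 4.2.**

1. *A solitary wave lies in $\mathcal S$ if and only if $\nu_2>0$. Consequently, $\mathcal S$ is relatively open in the set of even $H^3$ solutions of (2.2).*
2. *On $\mathcal S$ we have $\mu_1<0=\nu_1$.*
3. *If $(w,\lambda)\in\mathcal S$ and $\mathcal L$ has no even kernel, then $w$ satisfies (H2).*

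*Proof.* Since $\mathcal Lu_{\rm o}=0$, the value $\nu_1\le0$ is an eigenvalue. If $u$ is a corresponding eigenfunction, then $\operatorname{sgn}(x)|\tilde u|$ is also a minimizer, hence harmonic. So $\tilde u$ has a strict sign in the right half of $\Sigma$. In particular, $\nu_1$ is simple.

On $\mathcal S$, the function $u_{\rm o}$ is positive for $x>0$, so it cannot be orthogonal to $u$. Hence $\nu_1=0<\nu_2$. Conversely, if $\nu_2>0$, then $u_{\rm o}$ is the lowest odd eigenfunction. Then $w'$ has one sign on $(0,\infty)$, and that sign is negative since $w(0)>0$. This proves (1).

On $\mathcal S$, the even function $|\tilde u_{\rm o}|$ has $\mathcal E=0$ and is not harmonic. So $\mu_1<0$, which completes (2).

In the situation of (3), $\ker\mathcal L=\mathbb Ru_{\rm o}$. An element $\phi$ of $\ker L_w$ is smooth by Appendix A. By (4.4), $T\phi\in\mathbb Ru_{\rm o}$, so $\phi\in\mathbb Rw'$. ∎

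The next lemma is an elementary version of the index bounds in [22, 23].

**Lemma 4.3.** *If $(w,\lambda)\in\mathcal S$ and $\mu_2\ge0$, then $\rho(0)\le32$.*

*Proof.* Suppose that $\rho(0)>32$, and put $x_*=e^{-3\rho(0)}/(3\lambda)$. By (4.1), $(e^{-3\rho})'=3\lambda\sin\theta\le3\lambda$. Hence

$$
\lambda e^{3\rho}\ge\frac1{3(x+x_*)}\ge\frac1{6x}\qquad\text{for }x\ge x_* .
$$

By (4.1), (2.1) and the oddness of $\theta$,

$$
\rho(0)=\int_0^\infty K\theta=\int_0^\infty\theta\coth(\pi x/2)\,dx\ge\frac2\pi\int_0^\infty\theta\,\frac{dx}x .
$$

Using $\cos\theta\ge1-2\theta/\pi$ and $\lambda>1/4$, we find

$$
\int_{x_*}^{e^{-2}}\cos\theta\,\frac{dx}x\ge\log\frac1{x_*}-2-\rho(0)=2\rho(0)+\log(3\lambda)-2>18\pi+3 .
$$

Since $0\le\cos\theta\le1$, the interval $[x_*,e^{-2}]$ contains two intervals, separated by logarithmic distance $2$, on each of which this integral exceeds $9\pi$.

For such an interval $I$, let $\Phi=g(\log|\zeta-i|)$. Here $g=1$ on $\log I$, and $g$ decreases linearly to zero over a unit length on each side. Then $\iint|\nabla\Phi|^2=2\pi$, and on the top

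$$
\int\theta'\Phi^2=-2\int_0^\infty\theta\,(\Phi^2)'\le\pi .
$$

Therefore

$$
\mathcal E(\Phi)\le3\pi-\frac13\int_I\cos\theta\,\frac{dx}x<0 .
$$

The two test functions are even and have essentially disjoint supports. Hence $\mu_2<0$. ∎

### 4.3 The turning point

The following lemma excludes a secondary bifurcation. Its nodal step follows [10].

**Lemma 4.4.** *Let $(w,\lambda)\in\mathcal S$ with $\mu_2=0$. Every even $u\in\ker\mathcal L\setminus\{0\}$ satisfies*

$$
u(0)\ne0,\qquad \int e^{2\rho}wu\ne0 .
$$

*In particular, the even kernel is one-dimensional, and $\mu_3>0$.*

*Proof.* By Lemma 4.2, $\mathcal L\ge0$ on the orthogonal complement in $L^2(\mathbb R)$ of the first even eigenfunction $u_1$.

We claim that $\tilde u$ has at most two nodal domains in $\Sigma$. Suppose it has three, and let $\Phi_1,\Phi_2$ be its restrictions to two of them, extended by zero. Testing the equation for $\tilde u$ with $\Phi_k$ gives $\mathcal E(\Phi_k)=0$, so $\mathcal E$ vanishes on their span. Some nonzero $\Phi$ in the span has trace orthogonal to $u_1$. This $\Phi$ minimizes $\mathcal E$ among functions with its trace, so it is harmonic. But it vanishes on the third domain, a contradiction.

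Consequently, $u$ cannot have alternating signs at four points. Otherwise two disjoint arcs in $\Sigma$ would join the first point to the third and the second to the fourth, which is impossible. Alternating signs at $0\le t_1<t_2<t_3$ would give four such points, namely $-t_2,t_1,t_2,t_3$. So, after changing the sign of $u$ if necessary, there is $t_0\in(0,\infty]$ such that

$$
u\ge0\text{ and }u\not\equiv0\text{ on }[0,t_0),\qquad u\le0\text{ on }(t_0,\infty).
$$

The function $u=K^{-1}(Vu)$ decays exponentially, by the decay principle. Put $I_k=\int e^{2\rho}w^ku$ for $k=0,1$. Since $w$ is strictly decreasing on $(0,\infty)$,

$$
I_1-w(t_0)I_0=\int e^{2\rho}\big(w-w(t_0)\big)u>0,
$$

where $w(\infty)=0$. Pairing (4.3) with $u$ gives

$$
(1-\lambda)I_0=3\lambda I_1 .
$$

If $I_1=0$, then also $I_0=0$, which contradicts the previous inequality. Hence $I_1\ne0$.

Finally, choose $t\in(0,t_0)$ with $u(t)>0$. Join $-t+i$ to $t+i$ by a simple arc in the positive nodal domain. By the maximum principle, $\tilde u>0$ in the region between this arc and the top. If $u(0)=0$, Hopf's lemma gives $Ku(0)<0$. This contradicts $Ku(0)=V(0)u(0)=0$. ∎

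**Proof of Theorem 2.** By Appendix B, $\mathcal S$ contains waves with $\mu_2>0$. Define

$$
\lambda_*=\inf\{\lambda:\ (w,\lambda)\in\mathcal S,\ \mu_2>0\}.
$$

By Lemmas 4.3 and 4.1, a minimizing sequence has a subsequence converging to some $(w_*,\lambda_*)\in\mathcal S$. At the limit, $\mu_2\ge0$ and $\lambda_*>1/4$.

We regard $N$ as an analytic map from $H^3_{\rm even}\times(0,1)$ to $H^2_{\rm even}$. By Appendix A, $L_{w_*}$ is Fredholm of index zero on these spaces. If $\mu_2>0$ at the limit, then $L_{w_*}$ is invertible by Lemma 4.2. The implicit function theorem would then give waves in $\mathcal S$ with $\mu_2>0$ and $\lambda<\lambda_*$. So $\mu_2=0$. Let $u_*$ span the even kernel of $\mathcal L$.

Let $(\phi,\dot\lambda)$ lie in the kernel of $D_{(w,\lambda)}N$ at $(w_*,\lambda_*)$. Pairing (4.4) with $u_*$ and using Lemma 4.4 gives $\dot\lambda=0$. Hence $T\phi\in\mathbb Ru_*$, and the kernel is at most one-dimensional. Since $D_{(w,\lambda)}N$ has index one, it is onto, and its kernel is spanned by a vector $(\phi,0)$. By (4.5) and Lemma 4.4, $\phi(0)\ne0$.

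Near $(w_*,\lambda_*)$, the even solutions therefore form an analytic arc

$$
(w_t,\lambda(t))\in\mathcal S,\qquad t=w_t(0)-w_*(0),\qquad \lambda'(0)=0 .
$$

Let $\varphi_t$ be an eigenfunction for the simple eigenvalue $\mu_2(t)$, chosen continuously with $\varphi_0=u_*$. Pairing (4.4) with $\varphi_t$ gives an exchange formula of Crandall–Rabinowitz type [8],

$$
\mu_2(t)\,\langle T\partial_tw_t,\varphi_t\rangle=\lambda'(t)\int e^{2\rho}w_t\varphi_t .
$$

The inner product and the integral are continuous in $t$, by (4.5) and the uniform decay in Lemma 4.1. Both are nonzero at $t=0$. Thus $\mu_2(t)=c(t)\lambda'(t)$ for small $t$, where $c$ is continuous and has no zeros.

The minimizing subsequence eventually lies on the arc, and $\mu_2>0$ along it. So $\lambda(t)$ is not constant, and

$$
\lambda(t)-\lambda_*=bt^n(1+O(t)),\qquad b\ne0 .
$$

Suppose $n$ is odd. Then $\lambda'$, and hence $\mu_2$, has the same sign on both sides of $t=0$. This sign is positive for $\mu_2$, while $\lambda(t)$ takes values below $\lambda_*$. That contradicts the definition of $\lambda_*$. So $n$ is even, and $b>0$ because $\lambda\ge\lambda_*$ along the minimizing sequence.

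Each $\lambda>\lambda_*$ close to $\lambda_*$ is therefore attained at two values $t_1<0<t_2$. At both, $\mu_1<0<\mu_3$ and $\mu_2\ne0$. By Lemma 4.2, both waves satisfy (H2). ∎

### 4.4 Proof of Theorem 1 and Corollary 1

Take $Q_i=w_{t_i}$ from the preceding proof. These waves satisfy (H1) and (H2), and $Q_1(0)<Q_2(0)$. Let $\eta_1,\eta_2$ be their surfaces, and let $w^\sigma$ be given by Theorem 3.

By property 2 of that theorem, $\inf(1+Kw^\sigma)>0$ for small $\epsilon$. Lemma 2.1 then gives a solution of (1.1) with $m=\sqrt{1-\epsilon}$. It is smooth by the bootstrap in Lemma 4.1, with $\lambda/H$ in place of $\lambda$ in the last equation of (4.1).

Put $X_j=\int_0^{x_j}(1+Kw^\sigma)$. Property 2 gives $X_{j+1}-X_j=\ell+O(1)$. Within a fixed distance of $x_j$, the parameterization (2.5), translated by $X_j$, converges to that of $\eta_{\sigma_j}$. Far from all humps, both $\eta^\sigma$ and the sum of solitary waves are small. This proves the expansion in Theorem 1.

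By properties 3 and 4, $\eta^{S\sigma}=\eta^\sigma(\cdot+X_1(\sigma))$, and both $\eta^\sigma$ and $X_1$ depend continuously on $\sigma$. So $(\sigma,t)\mapsto\eta^\sigma(\cdot+t)$ is a continuous, equivariant map on the suspension of $S$ with roof function $X_1$.

For small $\epsilon$, the set where $\eta^\sigma>\eta_1(0)/2$ lies within a fixed distance of the points $X_j$. The maximum of $\eta^\sigma$ near $X_j$ is $\eta_{\sigma_j}(0)+o(1)$. Thus the surface determines the positions of its humps up to $O(1)$, and it determines their letters. In particular, *a translation or reflection that carries $\eta^\sigma$ to $\eta^{\sigma'}$ induces a translation or reflection of $\mathbb Z$ that carries $\sigma$ to $\sigma'$.*

A translation that fixes both $\eta^\sigma$ and the index of each hump is trivial, because its multiples would otherwise move a hump into a gap. So the map on the suspension is injective. The suspension is compact, so the map is a conjugacy. This proves Theorem 1.

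For $n\ge6$, repeat the word $1^{n-4}2122$ periodically. The resulting sequence has minimal period $n$, so its wave is periodic with $n$ humps per minimal period. Each long run of the letter $1$ is preceded by $22$ and followed by a single $2$. No reflection of $\mathbb Z$ preserves this sequence, so the wave has no vertical axis of symmetry.

Nonperiodic sequences give nonperiodic waves. By continuity in $\sigma$, the sequence $\cdots111222\cdots$ gives a wave whose translates approach the two periodic waves with constant words. Finally, a suspension of the full shift with a continuous positive roof function has positive topological entropy. ∎

## 5 Discussion

**Location of the waves.** The proof gives no numerical value for $\lambda_*$ or for the admissible size of $\epsilon$. We expect $\lambda_*^{-1/2}$ to be the maximal Froude number seen in computations, approximately $1.29$. We have not proved that $\lambda_*$ is the smallest value of $\lambda$ among all solitary waves.

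**Six humps.** Every periodic word in two letters of period at most five has a reflection symmetry. Six humps is therefore the minimum for asymmetry in this construction, which agrees with the number in Zufiria's computations [26, 27]. We do not exclude asymmetric waves with fewer crests elsewhere.

**Larger alphabets.** Theorem 3 holds, with the same proof, for any finite number of nondegenerate solitary waves of equal speed. Lemma 4.4 applies only at Morse index one, so further turning points would need a new argument.

**Infinite depth.** Our construction uses solitary waves with exponential tails, and these are not available in deep water. We make no claim about the asymmetric waves computed in [27].

## Appendix A: Commutator estimates

Let $K_1$ be principal value convolution with $tJ(t)$. Its symbol is a multiple of $(\xi\coth\xi)'$, so it is bounded on $L^2$. By (2.1),

$$
[K,\chi]v(x)=\mathrm{p.v.}\!\int J(t)\big(\chi(x)-\chi(x-t)\big)v(x-t)\,dt .
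$$

For $\chi\in C^2$ with values in a Hilbert space, Taylor's formula gives

$$
|[K,\chi]v(x)|\le|\chi'(x)||K_1v(x)|+\frac12\int t^2J(t)\sup_{|x'-x|\le|t|}|\chi''(x')|\;|v(x-t)|\,dt .\tag{A.1}
$$

The function $t^2J(t)$ is bounded and is $O(t^2e^{-\pi|t|})$ at infinity. Taking $\chi=1/\omega_s$, we obtain, for $\alpha\le1$,

$$
\|\omega_sK\omega_s^{-1}-K\|_{L^2\to L^2}\le C\alpha .\tag{A.2}
$$

Since $K$ commutes with derivatives, (2.3) follows from (A.2) and the Sobolev embedding.

Suppose that $w$ has bounded derivatives and $\inf a>0$. By (A.1), $L_w-2a^{1/2}Ka^{1/2}$ is bounded on $L^2$. So $L_w$ is self-adjoint with domain $H^1$.

If, in addition, $w$ and its derivatives decay, write

$$
L_w=2a(K-\lambda)-\lambda[K,w]-\lambda Kw-2\lambda^2w .
$$

For $0<\lambda<1$, the first term is an isomorphism $H^{k+1}\to H^k$. The others are bounded on every $H^k$. By (A.1) and the decay of $w$, they are compact from $H^{k+1}$ to $H^k$. Thus $L_w$ is Fredholm of index zero, also on even functions, and elements of its kernel are smooth.

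## Appendix B: Waves of small amplitude

We show that $\mathcal S$ contains waves with $\mu_2>0$, using a long-wave scaling as in [12]. Put $\lambda=1-\delta^2$ and $w(x)=\delta^2U(\delta x)$. Let $K_\delta$ have symbol $\delta\xi\coth(\delta\xi)$, and set $m_\delta=\delta^2(K_\delta-\lambda)^{-1}$. Equation (2.2) becomes

$$
U=\lambda m_\delta\Big(\tfrac32U^2+U(K_\delta-1)U+\tfrac12(K_\delta-1)U^2\Big).
$$

The symbols satisfy

$$
0\le K_\delta-1\le\delta|\xi|,\qquad 0<m_\delta\le\frac C{1+|\xi|},\qquad m_\delta\to m_0=(1+\xi^2/3)^{-1}\ \text{uniformly}.
$$

So the right side converges, in the norm of quadratic maps on $H^3$, to $\frac32m_0U^2$. The limit equation has the solution $U_0=\operatorname{sech}^2(\sqrt3x/2)$.

By the classical Pöschl–Teller formula, the compact operator $3m_0^{1/2}U_0m_0^{1/2}$ has simple eigenvalues

$$
\frac{12}{(j+2)(j+3)}=2,\ 1,\ \tfrac35,\ \dots\qquad(j\ge0),
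$$

with eigenfunctions of parity $(-1)^j$. The eigenvalue $1$ belongs to an odd eigenfunction. The implicit function theorem on even functions therefore gives solitary waves with $U\to U_0$ in $H^3$ as $\delta\to0$.

For these waves, (4.1) gives $V=\lambda+\delta^2(3U_0(\delta x)+o(1))$ uniformly in $x$. After rescaling,

$$
\delta^{-2}m_\delta^{1/2}\mathcal L\,m_\delta^{1/2}\longrightarrow I-3m_0^{1/2}U_0m_0^{1/2}
$$

in operator norm. In each parity class, the limit is positive definite on a subspace of codimension one. Hence $\mu_2>0$ and $\nu_2>0$ for small $\delta$. By Lemma 4.2, these waves lie in $\mathcal S$.
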